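\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\q}{\mathbb Q}\newcommand{\z}{\mathbb Z}\newcommand{\br}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\HH}{\mathbb H}\newcommand{\ba}{\backslash}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bH}{\mathbf H}\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
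\newcommand{\cO}{\mathcal O}\newcommand{\e}{\epsilon}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\He}{H}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ab}{ab}\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Rational points and effective equidistribution]{A power saving for rational points on homogeneous varieties and effective equidistribution of adelic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bL$ be a connected semisimple subgroup with finite centralizer in a connected semisimple group $\bG$ over a number field. We prove Manin's conjecture with a power saving error term for every smooth equivariant compactification of $\bL\ba\bG$ and every big line bundle. Gorodnik and Oh had found the order of magnitude when $\bL$ is maximal and there are finitely many rational orbits, and the asymptotic when moreover $\bG$ is simply connected. We also show that their formula fails, over a finite extension, for every $\bL$ with infinite centralizer. The proof rests on a polynomial rate of equidistribution for adelic periods which allows both intermediate subgroups and a non-compact ambient space.
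\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Manin's conjecture \cite{BM} predicts the growth of the number of rational points of bounded height on a variety over a number field $K$. Its strong form asks for a main term $T^aP(\log T)$, with $P$ a polynomial, and an error smaller by a power of $T$. We prove the strong form for compactifications of $\bU=\bL\ba\bG$, where $\bL\subset\bG$ are connected semisimple $K$-groups and $\bL$ has finite centralizer.

For wonderful compactifications of adjoint groups the conjecture was proved in \cite{STT} and \cite{GMO}. Gorodnik and Oh \cite{GO} treated maximal $\bL$ under further hypotheses, recalled below. Gorodnik, Takloo-Bighash and Tschinkel \cite{GTT} treated the diagonal subgroup of $\bL^n$. Recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} treated one-sided compactifications of semisimple groups, and quotients of simply connected $\bG$ by connected reductive subgroups whose derived group is spherical. These theorems of \cite{GTT,TTT} concern the anticanonical height. Like those of \cite{GO}, they have no error term. For diagonal subgroups an effective count was announced in \cite{BEG}.

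\subsection{Counting rational points of bounded height}
Our assumptions are:
\begin{enumerate}
\item[(i)] $\bG$ is a connected semisimple $K$-group;
\item[(ii)] $\bL\ne\bG$ is a connected semisimple $K$-subgroup whose centralizer in $\bG$ is a finite algebraic group.
\end{enumerate}
Let $\bX$ be a smooth projective $\bG$-variety over $K$ with dense orbit $\bU=\bL\ba\bG$, and let $\cL$ be a big line bundle on $\bX$. An \emph{adelic metrization} of $\cL$ is a family of $v$-adic metrics which are Lipschitz at the archimedean places, locally constant at the others, and induced by a model at almost all places. It defines a height $\He$, and we put
$$N_T(\bU):=\#\{x\in\bU(K):\He(x)<T\}.$$
Let $a$ be the least real number for which $a[\cL]+[K_\bX]$ lies in the closed effective cone, and let $b$ be the codimension of the smallest face containing this class.

\begin{Thm}\label{main}
Assume {\rm(i)} and {\rm(ii)}. For every $\bX$ and every adelically metrized big line bundle $\cL$, there exist $\delta>0$ and a polynomial $P$ of degree $b-1$, with positive leading coefficient, such that
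$$N_T(\bU)=T^aP(\log T)+O(T^{a-\delta}).$$
For $\cL=-K_\bX$ the leading coefficient of $P$ is Peyre's constant \cite{Pe,BT}.
\end{Thm}

For general $\cL$ the leading coefficient is a convergent sum of adelic volumes over the fibers of a map $\bU\to\bM\ba\bG$; see Proposition \ref{lead}.

The main theorem of \cite{GO} assumes in addition that $\bL$ is a maximal connected $K$-subgroup and that $\bG(K_v)$ is transitive on $\bU(K_v)$ for almost all $v$. It gives $N_T(\bU)\asymp T^a(\log T)^{b-1}$, with an asymptotic when $\bG$ is simply connected. Theorem \ref{main} removes these three restrictions and adds the error term. Examples are given in Section \ref{s:ex}.

In \cite{GO} the exponents are read off from the boundary. Let $D_\alpha$ be the $K$-irreducible components of $\bX\setminus\bU$. Write $\cL=\sum m_\alpha D_\alpha$ and $-K_\bX=\sum n_\alpha D_\alpha$ in $\Pic(\bX)\otimes\q$. Under (ii), Lemma \ref{cone} gives
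\begin{equation}\label{ab}
a=\max_\alpha n_\alpha/m_\alpha,\qquad b=\#\{\alpha:n_\alpha/m_\alpha=a\}.
\end{equation}
For an orbit $\bU\subset\mathbb P^d$, one applies \eqref{ab} to $\cO(1)$ on an equivariant resolution of the closure. Condition (ii) is exactly the geometric condition under which these exponents are always the right ones.

\begin{Thm}\label{sharp}
Assume {\rm(i)}, and let $\bL\ne\bG$ be any connected semisimple $K$-subgroup. Define $a$ and $b$ by \eqref{ab}.
\begin{enumerate}
\item If $\bL$ has finite centralizer, the asymptotic formula of Theorem \ref{main} holds for every orbit $\bU\subset\mathbb P^d$ of a $K$-point with stabilizer $\bL$.
\item Otherwise, after a finite extension of $K$, there is a closed orbit $\bU\subset\A^d\subset\mathbb P^d$ with stabilizer $\bL$ such that $a>0$ and $N_T(\bU)\ll T^{a/2}$.
\end{enumerate}
\end{Thm}

Part (2) does not contradict Manin's conjecture, since the effective cone may then be larger than the cone spanned by the boundary. Some varieties with infinite centralizer are still covered:

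\begin{Cor}\label{cent}
In Theorem \ref{main}, finiteness of the centralizer of $\bL$ may be replaced by the assumption that its identity component $\bZ$ is semisimple and that the left action of $\bZ$ on $\bU$ extends to $\bX$.
\end{Cor}

We prove no error term for the remaining compactifications, and we do not compute $\delta$.

\subsection{On the proofs}
As in \cite{DRS,EM,GO}, the count is expressed through periods $\cP_\bL f$ of a test function $f$ on $\bG(K)\ba\bG(\A)$. If $\bL$ is not maximal, these periods can stay close to those of an intermediate group $\bM$, and the points where this happens contribute to $P$. There are finitely many such $\bM$. By M\"obius inversion we write $\cP_\bL f=\sum_\bM\cQ_\bM f$, and we show that $\cQ_\bM f$ decays like a power of the height on $\bM\ba\bG$. This is modeled on the use of cumulants by Bj\"orklund and Gorodnik \cite{BG}.

We then integrate $\He^{-s}$ along the fibers of $\bU\to\bM\ba\bG$. All rational orbits in a fiber are treated at once, by a mean value formula which extends that of Borovoi and Rudnick \cite{BR} to groups that are not simply connected. The method of Chambert-Loir and Tschinkel \cite{CT2} expresses the result through Hecke $L$-functions. The decay of $\cQ_\bM f$ makes the integral over the base converge to the left of the line $\re s=a$.

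\subsection{Equidistribution of adelic periods}\label{ss:per}
By restriction of scalars we take $K=\q$. For a connected semisimple group $\bH$, write $\tilde\bH$ for its simply connected cover and $[\bH]=\bH(\q)\ba\bH(\A)$. Let $\cI$ be the set of connected $\q$-groups between $\bL$ and $\bG$. For $\bM\in\cI$ let $\pi_\bM:\bU\to\bU_\bM:=\bM\ba\bG$ be the projection. For $x\in\bU(\q)$ let $\bM_x$ be the stabilizer of $\pi_\bM(x)$. For $g\in\bG(\A)$ set
$$\cP_\bM f(x,g):=\int_{[\tilde\bM_x]}f(mg)\,dm,$$
with the invariant probability measure. Let $h_\bM(xg)\ge1$ be the height of $\pi_\bM(xg)$, defined in \S\ref{ss:int}. Let $\|f\|$ be the least $C$ such that $|f|\le C$ and $|f(\xi k)-f(\xi)|\le C\|k-1\|$ for all $\xi\in[\bG]$ and $k\in\bG(\br)$.

\begin{Thm}\label{per}
Assume {\rm(i)} and {\rm(ii)}, and let $W\subset\bG(\A_f)$ be a compact open subgroup. There is $\delta>0$ such that for all $\bM\in\cI\setminus\{\bL\}$, $x\in\bU(\q)$, $g\in\bG(\A)$ and all $W$-invariant $f$ on $[\bG]$,
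$$|\cP_\bL f(x,g)-\cP_\bM f(x,g)|\ll\|f\|\max_{\bM'\in\cI,\ \bM'\not\supset\bM}h_{\bM'}(xg)^{-\delta}.$$
\end{Thm}

Polynomial rates for adelic periods are due to Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV} for geometrically maximal subgroups, and to Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} for arbitrary semisimple subgroups of anisotropic $\bG$. Diagonal subgroups are studied in \cite{BEG}. We follow the strategy which Einsiedler, Margulis and Venkatesh \cite{EMV} introduced for real groups: the spectral gap supplies generic points, a closing lemma puts two of them in transversal position, and Ratner's polynomial divergence yields extra invariance. Two devices shorten the proof. The closing lemma is deduced from a non-divergence estimate for a modified norm. The generation of subgroups is carried out over a Robinson field \cite{Ro}, where almost invariance defines an actual group.

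\medskip
\noindent{\bf Organization:} Section \ref{s:vol} concerns heights and their integrals along fibers. Section \ref{s:ex} gives examples and deduces Theorem \ref{sharp} and Corollary \ref{cent}. In Section \ref{s:per} we derive Theorem \ref{per} from a statement at a single scale, Theorem \ref{scale}. Theorem \ref{main} is proved in Section \ref{s:count}. The last two sections prove Theorem \ref{scale}.

\section{Heights and volume estimates}\label{s:vol}
Restriction of scalars preserves (i) and (ii). It does not change $N_T(\bU)$, $a$, $b$ or Peyre's constant \cite{Lo}. We therefore take $K=\q$, except in Section \ref{s:ex}. Implied constants, including those in exponents $O(1)$, depend only on the data of the theorems and on choices made once and for all. The letter $\ell$ denotes a prime. We fix a finite set of places $\Sigma_0\ni\infty$, so large that the finitely many varieties, morphisms and linear maps fixed in the paper have good reduction outside $\Sigma_0$. Adelic groups and homogeneous spaces carry their Tamagawa measures, and $u_0$ is the base point of $\bU$.

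\subsection{Intermediate subgroups}\label{ss:int}
By (ii), $\bL$ has finite index in its normalizer. A theorem of Luna \cite{Lu} then says that every $\bL$-fixed vector in a representation of $\bG$ has a closed orbit. Hence, if the vector is non-zero, some homogeneous invariant polynomial of positive degree does not vanish at it. The next lemma is known (cf.\ \cite{EMV}).

\begin{Lem}\label{fin}
There are a number field $E$ and a finite set $\bar\cI$ of connected semisimple $E$-subgroups containing $\bL$ such that, for any field $k\supset E$, every subalgebra of $\fg\otimes k$ containing $\fl$ is $\Lie(\bS)\otimes k$ for some $\bS\in\bar\cI$. Each $\bS\in\bar\cI$ is the identity component of the stabilizer of a Pl\"ucker vector $w_\bS\in\wedge^{\dim\bS}\fg$ of $\Lie(\bS)$, and $\bL$ projects non-trivially to every simple factor of $\bS$.
\end{Lem}
\begin{proof}
Work over an algebraically closed field, and let $\fs\supset\fl$ be a subalgebra. Since $\fg$ has no $\bL$-fixed vector, $\fs=[\fl,\fs]$. Thus $\fs$ is perfect and annihilates its Pl\"ucker vector. This vector has a closed orbit, so its stabilizer is reductive by Matsushima's criterion. Now $\fs$ is an ideal in the Lie algebra of the stabilizer, and no non-zero ideal of that algebra commutes with $\fl$. So $\fs$ is the whole algebra, it is semisimple, and $\fl$ projects non-trivially to each simple ideal. The subalgebras of a given dimension containing $\fl$ form a closed $\q$-subscheme of a Grassmannian. It misses the quadric on which the Killing form degenerates, hence is finite.
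\end{proof}

We enlarge $E$ so that it is Galois and splits all $\bS\in\bar\cI$. The finite set $\cI$ is a lattice under inclusion, with operations $\wedge$ and $\vee$. For $x\in\bU(\q)$, the connected $\q$-groups containing $\bL_x$ are exactly the $\bM_x$ with $\bM\in\cI$. Indeed, the cocycle defining $x$ has values in $\bL$ and so normalizes every intermediate group. We also write $\bM_z$ for $\bM_x$ when $z=\pi_\bM(x)$.

Fix a faithful representation $V=\q^N$ of $\bG$, acting on the right, which contains the exterior algebra of $\fg$. On $V$ and its exterior powers we use the Euclidean norm at $\infty$ and the maximum norm at each prime. Matrices have the operator norm. Put $\|wg\|=\prod_v\|wg_v\|_v$. For a rational subspace $V'$ with Pl\"ucker vector $w$, put $\hgt_g(V')=\|wg\|$.

For $\bM\in\cI$ take $w_\bM$ rational, and let $z\mapsto w_\bM(z)$ be the orbit map $\bU_\bM\to V$. Define
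$$h_{\bM,v}(z)=\max(1,\|w_\bM(z_v)\|_v),\qquad h_\bM(z)=\prod_vh_{\bM,v}(z)\qquad(z\in\bU_\bM(\A)).$$
For $y\in\bU(\A)$ we write $h_\bM(y)=h_\bM(\pi_\bM(y))$.

\begin{Lem}\label{hts}
\begin{enumerate}
\item For a fixed regular function $\Phi$ on $\bU_\bM$, we have $\prod_v\max(1,|\Phi(z_v)|_v)\ll h_\bM(z)^{O(1)}$.
\item If $\bM_3\supset\bM_1\wedge\bM_2$, then $h_{\bM_3}\ll(h_{\bM_1}h_{\bM_2})^{O(1)}$.
\item We have $h_\bM(xg)\asymp\hgt_g(\fm_x)$. Also $\hgt_g(V')\gg1$ for every non-zero $\bL_x$-invariant rational subspace $V'\subset V$.
\end{enumerate}
\end{Lem}
\begin{proof}
The orbits of $w_\bM$ and $(w_{\bM_1},w_{\bM_2})$ are closed, so the morphisms
\begin{equation}\label{finmor}
\bU_\bM\to V\quad\text{and}\quad\bU_{\bM_1\wedge\bM_2}\to V\oplus V
\end{equation}
are finite. The resulting integral equations give (1) and (2). An invariant polynomial not vanishing at $w_\bM$ shows that $\|w_\bM(z_v)\|_v\ge c_v>0$, with $c_v=1$ for almost all $v$. This gives the first part of (3). The Pl\"ucker vector $w$ of $V'$ is $\bL_x$-fixed. So $\Phi(w)\ne0$ for one of finitely many fixed homogeneous invariants $\Phi$, and $1=\prod_v|\Phi(wg_v)|_v\ll\|wg\|^{\deg\Phi}$.
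\end{proof}

For $z\in\bU_\bM(\A)$ let $\Sigma(z)=\Sigma_0\cup\{\ell:h_{\bM,\ell}(z)>1\}$, and let $n(z)$ be the product of the primes in $\Sigma(z)$. Then $n(z)\ll h_\bM(z)$. For $\ell\notin\Sigma(z)$ the point $z_\ell$ is integral. By Lang's theorem and Hensel's lemma it then lies in $\pi_\bM(u_0)\bG(\z_\ell)$.

\subsection{Heights}
\begin{Lem}\label{cone}
The $D_\alpha$ form a basis of $\Pic(\bX)\otimes\q$ and span the effective cone. Moreover $n_\alpha\ge1$.
\end{Lem}
\begin{proof}
The variety $\bU$ is affine, has no non-constant units and has finite Picard group. So the $D_\alpha$ are divisors and form a basis. Suppose that $D=\sum k_\alpha D_\alpha$ has a non-zero section. A basis of the $\bG$-module $H^0(\bX,D)\subset\q[\bU]$ defines a non-zero equivariant map from $\bU$ to a representation. By Luna's theorem, a homogeneous polynomial of some degree $d>0$ in this basis is a non-zero constant. Thus $1\in H^0(\bX,dD)$, that is, all $k_\alpha\ge0$. Finally, the vector fields from $\fg$ are tangent to the boundary. A wedge product of $\dim\bU$ of them gives a non-zero section of $-K_\bX-\sum D_\alpha$.
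\end{proof}

Hence $m_\alpha>0$ and \eqref{ab} holds. Call $D_\alpha$ \emph{critical} if $n_\alpha/m_\alpha=a$. After an equivariant modification of $\bX$ we may assume that the boundary has geometrically strict normal crossings, and that each $\pi_\bM$ extends to a morphism from $\bX$ to an equivariant compactification of $\bU_\bM$. Exceptional divisors occur in $a\cL+K_\bX$ with positive coefficients, so the set of critical components is unchanged.

The section of a power of $\cL$ with divisor on the boundary extends $\He$ to a function $\prod_v\He_v$ on $\bU(\A)$. The ratio $\He_v(yg)/\He_v(y)$ extends to a positive function on $\bX(\q_v)\times\bG(\q_v)$, which is locally constant or locally Lipschitz. So $\He$ is invariant under a compact open subgroup $W=\prod W_\ell$ with $W_\ell\subset\mathrm{GL}_N(\z_\ell)$ and $W_\ell=\bG(\z_\ell)$ for $\ell\notin\Sigma_0$. Also
\begin{equation}\label{lip}
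\He(yk)=(1+O(\|k-1\|))\He(y)\qquad\text{for $k\in\bG(\br)$ near $1$}.
\end{equation}

Put $e_\alpha(s)=m_\alpha s-n_\alpha+1$. Then $e_\alpha(a)\ge1$, with equality exactly for critical $D_\alpha$. The standard computation in coordinates adapted to the boundary \cite[\S4.1]{CT2} gives $\eta_0\in(0,1/4)$ such that the following hold for small $\eta>0$ and $a-\eta\le\sigma\le a+1$.
\begin{enumerate}
\item[(V1)] For each $v$, the integral $\int_{\bU(\q_v)}\He_v^{-\sigma}$ is bounded.
\item[(V2)] For $\ell\notin\Sigma_0$, the set $\bU(\z_\ell)$ contributes $1+O(\ell^{-2})$ to this integral, and its complement contributes $O(\ell^{-1+O(\eta)})$. The points of $\bX(\z_\ell)$ which meet a non-critical component, or meet the boundary with total multiplicity at least two, contribute $O(\ell^{-1-\eta_0})$.
\end{enumerate}
Constants in exponents $O(\eta)$ never depend on $\eta$.

\subsection{A mean value formula}
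Fix $\bM\in\cI$, $x\in\bU(\q)$ and $g\in\bG(\A)$. Put $z=\pi_\bM(x)$, $\Sigma=\Sigma(zg)$, $\bY_z=\pi_\bM^{-1}(z)$ and $\bY=\bL\ba\bM$.

For connected semisimple $\bH$ let $F_\bH=\ker(\tilde\bH\to\bH)$, with Cartier dual $\hat F_\bH$. It is unchanged by inner twisting. We use the following facts; see \cite[Ch.~5--7]{PR}, \cite{Sa} and \cite[Thm.~5.12]{Bo2}.
\begin{enumerate}
\item[(G1)] The connecting maps $\bH(\q_\ell)/\tilde\bH(\q_\ell)\to H^1(\q_\ell,F_\bH)$ and $H^1(\q_\ell,\bH)\to H^2(\q_\ell,F_\bH)$ are bijective.
\item[(G2)] The map $H^1(\q,\bH)\to H^2(\q,F_\bH)$ is a bijection between the classes trivial over $\br$. A class in $H^1(\q,F_\bH)$ trivial over $\br$ comes from $\bH(\q)\cap\bH(\br)^\circ$. The group $\bH(\q)$ is dense in $\bH(\br)$, and $H^1(\q,F_\bH)\to H^1(\br,F_\bH)$ is onto.
\item[(G3)] The Tamagawa number is $\tau(\bH)=|\hat F_\bH(\q)|/|\Sha^2(F_\bH)|$, and $\Sha^2(F_\bH)$ is dual to $\Sha^1(\hat F_\bH)$. Here $\Sha^i$ denotes the everywhere locally trivial classes.
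\end{enumerate}

We need an abelianization map in the sense of \cite{Bo2,De}. Let $C$ be the complex $F_\bL\to F_\bM$ in degrees $-1,0$. For a field $k\supset\q$ there is an exact sequence
$$H^1(k,F_\bL)\to H^1(k,F_\bM)\to\HH^1(k,C)\to H^2(k,F_\bL)\to H^2(k,F_\bM).$$
Let $y,y'\in\bU(k)$ lie in the same fiber of $\pi_\bM$. Choose $m\in\tilde\bM_y(\bar k)$ with $y'=ym$, and write $m\,{}^\sigma m^{-1}=l_\sigma c_\sigma$ with $l_\sigma\in\tilde\bL_y$ and $c_\sigma\in F_\bM$. The pair $(\partial l,c)$ defines a class $\ab(y,y')\in\HH^1(k,C)$, independent of the choices. It is invariant under simultaneous translation by $\bG(k)$, and
$$\ab(y,y'')=\ab(y,y')+\ab(y',y'').$$
For $m\in\bM_y(k)$, the class $\ab(y,ym)$ is the image $[m]$ of $m$ through $H^1(k,F_\bM)$. The image of $\ab(y,y')$ in $H^2(k,F_\bL)$ is that of the class of $y'$ in $H^1(k,\bL_y)$. The same construction with \'etale covers shows that $\ab(u_0,\cdot)$ is the evaluation of a class in $\HH^1(\bY,C)$. This class extends over the primes outside $\Sigma_0$.

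\begin{Lem}\label{orb}
\begin{enumerate}
\item $\ab(x,\cdot)$ is a bijection $\bY_z(\q_\ell)/\tilde\bM_z(\q_\ell)\to\HH^1(\q_\ell,C)$.
\item It maps $\bY_z(\q)\cap x\tilde\bM_z(\br)$ onto the classes in $\HH^1(\q,C)$ that are trivial over $\br$. Two such points are $\bM_z(\q)$-conjugate if and only if their classes have the same image in $H^2(\q,F_\bL)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The $\bM_z(k)$-orbits correspond to $\ker(H^1(k,\bL_x)\to H^1(k,\bM_z))$. Over $\q_\ell$, this is $\ker(H^2(k,F_\bL)\to H^2(k,F_\bM))$ by (G1). Over $\q$, by (G2), the orbits meeting the connected component $x\tilde\bM_z(\br)$ correspond to the elements of the latter kernel which are trivial over $\br$.

Within the orbit of $y$ we have $\ab(x,ym)=\ab(x,y)+[m]$. Over $\q_\ell$, the class $[m]$ runs through $\coker(H^1(k,F_\bL)\to H^1(k,F_\bM))$, and vanishes exactly when $m\in\bL_y(\q_\ell)\tilde\bM_z(\q_\ell)$. Over $\q$, (G2) shows that an element of this cokernel which dies over $\br$ has a representative trivial over $\br$. Hence it equals $[m]$ with $m\in\bM_z(\q)\cap\bM_z(\br)^\circ$.
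\end{proof}

Let $\hat C$ be the complex $\hat F_\bM\to\hat F_\bL$ in degrees $0,1$, and set $\cB_\Sigma=\HH^1(\z[1/n(zg)],\hat C)$. By Kummer theory $|\cB_\Sigma|\le2^{O(|\Sigma|)}$. For $\psi\in\cB_\Sigma$ and $y\in\bY_z(\A)$ put
$$\psi(x,y)=\exp\Big(2\pi i\sum_v\operatorname{inv}_v(\psi\cup\ab(x,y_v))\Big).$$
Let $W'=\prod_{\ell\notin\Sigma}(\bM_z(\q_\ell)\cap g_\ell W_\ell g_\ell^{-1})$. Each factor is conjugate to $\bM(\z_\ell)$. By Lang's theorem its image in $\HH^1(\q_\ell,C)$ is the group of unramified classes, that is, the image of $\HH^1(\z_\ell,C)$.

\begin{Prop}\label{mean}
For every integrable $W'$-invariant function $\Phi$ on $\bY_z(\A)$,
$$\int_{[\tilde\bM_z]}\sum_{y\in\bY_z(\q)}\Phi(ym)\,dm=\frac1{|\Pic\bY|}\sum_{\psi\in\cB_\Sigma}\int_{\bY_z(\A)}\Phi(y)\psi(x,y)\,dy.$$
\end{Prop}
\begin{proof}
As in \cite[\S4]{GO}, the group $M^\sharp=\bM_z(\q)\tilde\bM_z(\A)W'$ is open, normal and of finite index in $\bM_z(\A)$. The left side equals the average over $\bM_z(\q)\ba M^\sharp$. Unfolding turns it into $\int\Phi\Theta\,dy$, where
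$$\Theta=\frac{\tau(\bL)}{\tau(\bM)}\sum_{x'\in\bY_z(\q)/\bM_z(\q)}[\bM_z(\A):M^\sharp\bL_{x'}(\A)]\,\mathbf 1_{x'M^\sharp}.$$
Every component of $\bY_z(\br)$ contains a rational point \cite{Bo3}. By reciprocity, $\psi(x,y)$ does not depend on the choice of $x\in\bY_z(\q)$. So it suffices to compute $\Theta(y)$ when $y_\infty\in x\tilde\bM_z(\br)$.

An orbit contributes to $\Theta(y)$ exactly when it has a representative $x'\in y\tilde\bM_z(\A)W'$. By (G1) the index in the sum is the same for all such $x'$ and $y$. Consider the set of $\xi\in\HH^1(\q,C)$ such that $\xi-\ab(x,y_v)$ is zero for $v\in\Sigma$ and unramified for $v\notin\Sigma$. By Lemma \ref{orb}, the contributing orbits correspond to the image of this set in $H^2(\q,F_\bL)$. The set is empty or is a coset of a subgroup independent of $y$. By Poitou--Tate duality it is non-empty exactly when $\psi(x,y)=1$ for all $\psi\in\cB_\Sigma$. (In the Artin--Verdier form \cite[II.3]{Mi}, this duality extends from finite modules to $C$ by the five lemma.) Hence $\Theta(y)=c\sum_\psi\psi(x,y)$ for a constant $c$.

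To find $c$, average both sides over $y=xm$, where $m\in\bM_z(\A_f)$ runs through representatives of $\bM_z(\A)/M^\sharp$. The average of $\Theta$ is $\tau(\bL)/\tau(\bM)$ times the number of rational orbits in $x\bM_z(\A)$, that is,
$$\frac{\tau(\bL)}{\tau(\bM)}\,|\ker(\Sha^2(F_\bL)\to\Sha^2(F_\bM))|.$$
On the other side, only those $\psi$ survive whose image in $H^1(\q,\hat F_\bM)$ is trivial at all primes, hence also at $\infty$ by Chebotarev's theorem. Their number is
$$|\coker(\hat F_\bM(\q)\to\hat F_\bL(\q))|\cdot|\ker(\Sha^1(\hat F_\bM)\to\Sha^1(\hat F_\bL))|.$$
By (G3), $1/c=|\ker(\hat F_\bM(\q)\to\hat F_\bL(\q))|=|\Pic\bY|$.
\end{proof}

\subsection{Height integrals on the fibers}
Call $D_\alpha$ \emph{horizontal} for $\bM$ if it dominates $\bU_\bM$. Equivalently, no regular function on $\bU_\bM$ has a pole along $D_\alpha$. Let $b_\bM\le b$ be the number of critical horizontal components. Use a $\bG$-invariant family of gauge forms on the fibers of $\pi_\bM$, and set
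$$Z_z(s,g)=\int_{[\tilde\bM_z]}\sum_{y\in\bY_z(\q)}\He(ymg)^{-s}dm,\qquad I_v(z',\sigma)=\int_{\pi_\bM^{-1}(z')(\q_v)}\He_v^{-\sigma}.$$

\begin{Prop}\label{fiber}
For small $\eta>0$, the function $(s-a)^{b_\bM}Z_z(s,g)$ extends holomorphically from $\sigma:=\re s>a$ to $\sigma>a-\eta$. For $a-\eta<\sigma\le a+1$ it is
$$\ll_\eta|s|^{O(1)}\,n(zg)^{O(\eta)}\prod_{v\in\Sigma(zg)}I_v(zg_v,\sigma).$$
\end{Prop}
\begin{proof}
Over $\bU_\bM$, the variety $\bX$ is a homogeneous bundle. So its fiber $\bar\bY\supset\bY$ is smooth, with normal crossings boundary. As $\bM$ is connected, the components of this boundary are the $D_\alpha\cap\bar\bY$ with $D_\alpha$ horizontal. They have the same $m_\alpha$ and $n_\alpha$. Thus (V1) and (V2) hold for the fibers.

Apply Proposition \ref{mean} to $\Phi(y)=\He(yg)^{-s}$. Each $\psi$ gives an Euler product, whose factor at $v\in\Sigma$ is bounded by $I_v(zg_v,\sigma)$. For $\ell\notin\Sigma$, translation by an element of $g_\ell\bG(\z_\ell)$ identifies $\bY_z$ with $\bY$. The factor at $\ell$ is therefore a root of unity, independent of $s$ and equal to $1$ for almost all $\ell$, times
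$$J_\ell(s)=\int_{\bY(\q_\ell)}\He_\ell(y)^{-s}\exp(2\pi i\operatorname{inv}_\ell\beta_\psi(y))\,dy.$$
Here $\beta_\psi=\psi\cup\ab(u_0,\cdot)\in\Br\bY$. This class has bounded order and extends to the model over $\z_\ell$, so it vanishes on $\bY(\z_\ell)$.

Let $D'_\alpha$ be the part of $D_\alpha\cap\bar\bY$ where the boundary is smooth. Let $K_\alpha$ be its field of constants, and $r_\alpha\in H^1(D'_\alpha,\q/\z)$ the residue of $\beta_\psi$. If $y$ meets $D'_\alpha$ transversally at $\bar y$, then $\operatorname{inv}_\ell\beta_\psi(y)$ is the value of $r_\alpha$ on the Frobenius at $\bar y$ \cite[Cor.~2.4.3]{Ha}. By (V2),
$$J_\ell(s)=1+\sum_\alpha\ell^{-e_\alpha(s)}\cdot\ell^{1-\dim\bY}\sum_{\bar y\in D'_\alpha(\mathbb F_\ell)}\exp(2\pi i\,r_\alpha(\bar y))+O(\ell^{-1-\eta_0}),$$
where $\alpha$ runs over the critical horizontal components.

Over $\bar\q$ there are finitely many possibilities for $r_\alpha$, so the Lang--Weil estimate applies uniformly to the corresponding covers. If $r_\alpha$ is geometrically non-trivial, the normalized sum over $\bar y$ is $O(\ell^{-1/2})$. Otherwise $r_\alpha$ is a Hecke character $\chi_\alpha$ of $K_\alpha$, of bounded order and unramified outside $\Sigma$. The normalized sum is then $\sum\chi_\alpha(\mathfrak p)+O(\ell^{-1/2})$, over the primes $\mathfrak p$ of norm $\ell$. Hence $\prod_{\ell\notin\Sigma}J_\ell(s)$ is a uniformly bounded holomorphic function times a product of at most $b_\bM$ partial $L$-functions $L^\Sigma(e_\alpha(s),\chi_\alpha)$. Their conductors are $\ll n(zg)^{O(1)}$. The convexity bound and the estimate $2^{O(|\Sigma|)}\ll_\eta n(zg)^\eta$ finish the proof.
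\end{proof}

\section{Examples and the role of the centralizer}\label{s:ex}
\subsection{Examples}
\begin{enumerate}
\item (symmetric varieties) Every connected semisimple symmetric subgroup satisfies (ii). For $\bG$ absolutely almost simple, and simply connected or adjoint, Borovoi's appendix to \cite{GO} shows that only six families satisfy the transitivity hypothesis of that paper. The variety $\mathrm{SO}_n\ba\mathrm{SL}_n$ of symmetric matrices of determinant one, $n\ge3$, is not among them.
\item (irreducible subgroups) By Schur's lemma, (ii) holds for any proper connected semisimple $\bL\subset\mathrm{SL}_n$ acting absolutely irreducibly. Such a group need not be maximal or spherical.
\item (diagonal subgroups) The diagonal in $\bL^n$ satisfies (ii) for $n\ge2$. This extends the theorem of \cite{GTT} to all big line bundles, with an error term.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cent}]
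The group $\bZ\times\bG$ acts on $\bX$, and the stabilizer of $u_0$ is $\{(c,cl):c\in\bZ,\ l\in\bL\}$. This group is connected and semisimple, and its centralizer is finite because $\bZ$ has finite center. Apply Theorem \ref{main}.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
For (1), apply Theorem \ref{main} to the pull-back of $\cO(1)$ to an equivariant resolution of the closure of $\bU$.

For (2), note that the centralizer is reductive, so after extending $K$ it contains a split torus $\mathbf T$ of dimension one. Then $\bU$ is a $\mathbb G_m$-torsor over the affine variety $\bL\mathbf T\ba\bG$. So $\bU$ is the complement of the zero section $D_0$ in an equivariant line bundle with affine total space $\bU^+$. Since $\mathbf T$ acts on $\fg/\fl$ with determinant one, the invariant volume form on $\bU$ is $\mathbb G_m$-invariant. It therefore has a simple pole along $D_0$.

Choose equivariant closed embeddings $j_0:\bU\to\A^{d_0}$ and $j:\bU^+\to\A^{d_1}$ into representations. Let $m_0\ge1$ be the order of the pole of $j_0$ along $D_0$. Embed $\bU$ by $(j_0,j^{\otimes k})$; the order of the pole is still $m_0$. The number $a$ in \eqref{ab} is independent of the resolution, and $D_0$ appears on a suitable one. Hence $a\ge1/m_0$. On the other hand the height of $x$ is $\gg\He(1:j(x))^k$, so Schanuel's theorem gives $N_T(\bU)\ll T^{(d_1+1)/k}$. Take $k=2m_0(d_1+1)$. \qed

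\section{Equidistribution of adelic periods}\label{s:per}
After shrinking it, the group $W$ in Theorem \ref{per} has the product form of Section \ref{s:vol}. The following theorem is proved in Sections \ref{s:inv} and \ref{s:nd}.

\begin{Thm}\label{scale}
There is $A_0\ge1$ with the following property. Let $R\ge A_0$, $x\in\bU(\q)$, $g\in\bG(\A)$, and let $\bM'\subset\bM$ belong to $\cI$. Suppose that
\begin{enumerate}
\item some prime $p\le R$ outside $\Sigma(\pi_{\bM'}(xg))$ splits completely in $E$;
\item $h_\bM(xg)\le R$, and $h_{\bM''}(xg)\ge R^{A_0}$ for all $\bM''\in\cI$ with $\bM'\subset\bM''\subsetneq\bM$.
\end{enumerate}
Then $|\cP_{\bM'}f(x,g)-\cP_\bM f(x,g)|\le\|f\|/R$ for all $W$-invariant $f$.
\end{Thm}

Define $\cQ_\bM f$ by
\begin{equation}\label{mob}
\cP_\bM f=\sum_{\bM'\supset\bM}\cQ_{\bM'}f,\quad\text{that is,}\quad\cQ_\bM f=\sum_{\bM'\supset\bM}c(\bM,\bM')\cP_{\bM'}f,
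\end{equation}
where $c$ is the M\"obius function of $\cI$. Then $\cQ_\bM f(x,g)$ depends only on $z=\pi_\bM(x)$ and $g$, and is left invariant in $g$ under $\tilde\bM_z(\A)$. Theorem \ref{per} follows at once from \eqref{mob} and the next result.

\begin{Thm}\label{cum}
There is $\delta_0>0$ such that $|\cQ_\bM f(x,g)|\ll\|f\|\,h_\bM(xg)^{-\delta_0}$ for all $\bM\in\cI$ and all $W$-invariant $f$.
\end{Thm}
\begin{proof}
We may assume that $h=h_\bM(xg)$ is large. Fix a large $B\ge A_0$. For some $R=h^{1/B^j}$ with $1\le j\le|\cI|+1$, none of the heights $h_{\bM'}(xg)$ lies in $(R,R^B]$. Consider the set of $\bM'\supset\bM$ with $h_{\bM'}(xg)\le R$. It contains $\bG$ but not $\bM$. By Lemma \ref{hts}(2) and the gap, it is closed under $\wedge$ and under passing to larger groups. So it equals $\{\bM':\bM'\supset\bN\}$ for some $\bN\supsetneq\bM$.

The set $\Sigma(\pi_\bM(xg))$ has $O(\log h)$ elements. By Chebotarev's theorem, some prime $p\le R$ outside it splits completely in $E$. For each $\bM'\supset\bM$, Theorem \ref{scale} now applies to the pair $\bM'\subset\bM'\vee\bN$. Hence
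$$\cQ_\bM f=\sum_{\bM'\supset\bM}c(\bM,\bM')\cP_{\bM'\vee\bN}f+O(\|f\|/R).$$
But $\cP_{\bM'\vee\bN}f=\sum_{\bM''\supset\bM'}\mathbf 1_{\bM''\supset\bN}\,\cQ_{\bM''}f$. By M\"obius inversion the displayed sum equals $\mathbf 1_{\bM\supset\bN}\,\cQ_\bM f=0$.
\end{proof}

\section{Counting rational points of bounded height}\label{s:count}
Let $\Psi(z,g)$ be a function on $\bU_\bM(\q)\times\bG(\A)$ with $\Psi(z\gamma^{-1},\gamma g)=\Psi(z,g)$ for $\gamma\in\bG(\q)$. Under positivity or absolute convergence,
$$\int_{[\bG]}\sum_z\Psi(z,g)\,dg=\sum_{z\in\bU_\bM(\q)/\bG(\q)}\int_{\bM_z(\A)\ba\bG(\A)}\int_{[\bM_z]}\Psi(z,mg)\,dm\,dg.$$
We use two consequences.
\begin{enumerate}
\item[(U1)] The integral is unchanged if $\Psi(z,g)$ is replaced by $\int_{[\tilde\bM_z]}\Psi(z,mg)\,dm$.
\item[(U2)] If $|\Psi(z,g)|\le\Psi_0(zg)$, the integral is $\ll\int_{\bU_\bM(\A)}\Psi_0$. Indeed, by (G2) an adelic orbit contains at most $|\Sha^2(F_\bM)|$ rational orbits.
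\end{enumerate}
Put $Z(s,g)=\sum_{x\in\bU(\q)}\He(xg)^{-s}$ and $Z_f(s)=\int_{[\bG]}Z(s,g)f(g)\,dg$.

\begin{Prop}\label{cont}
For some $\eta>0$ and all $W$-invariant $f$ with $\|f\|<\infty$, the function $(s-a)^bZ_f(s)$ is holomorphic for $\re s>a-\eta$. It is $\ll|s|^{O(1)}\|f\|$ for $a-\eta<\re s\le a+1$.
\end{Prop}
\begin{proof}
For $\re s>a$, all integrals below converge absolutely by (U2) for $\bL$. By (U1) for $\bL$ we may replace $f(g)$ by $\cP_\bL f(x,g)$. Inserting \eqref{mob} and applying (U1) for each $\bM$, we obtain
\begin{equation}\label{dec}
Z_f(s)=\sum_{\bM\in\cI}\int_{[\bG]}\sum_{z\in\pi_\bM(\bU(\q))}\cQ_\bM f(z,g)\,Z_z(s,g)\,dg.
\end{equation}
Multiply the term of $\bM$ by $(s-a)^{b_\bM}$. By Theorem \ref{cum}, Proposition \ref{fiber} and (U2), for small $\eta$ it is dominated by $|s|^{O(1)}\|f\|$ times
$$\int_{\bU_\bM(\A)}n(z)^{-\delta_0/2}\prod_{v\in\Sigma(z)}I_v(z_v,\sigma)\,dz.$$
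This is an Euler product. Its factors at $\Sigma_0$ are bounded by (V1) and Fubini's theorem. A point of $\bU(\q_\ell)$ above a non-integral point is non-integral. So by (V2) the factor at $\ell\notin\Sigma_0$ is $1+O(\ell^{-2})+O(\ell^{-1-\delta_0/2+O(\eta)})$. For small $\eta$ the product converges uniformly.
\end{proof}

\subsection{The error term}\label{ss:err}
For $f\ge0$ the function
$$N_f(T)=\int_{[\bG]}\#\{x\in\bU(\q):\He(xg)<T\}f(g)\,dg$$
is non-decreasing, and $Z_f(s)=\int T^{-s}dN_f(T)$. The Tauberian theorem of \cite[Appendix]{CT1} gives
$$N_f(T)=T^aP_f(\log T)+O(\|f\|T^{a-\delta_1})$$
with $\deg P_f<b$ and $\delta_1>0$. Its proof is a contour shift for a Riesz mean followed by differencing, so the constants depend only on the bound in Proposition \ref{cont}.

Choose a $W$-invariant $f_\e\ge0$ of integral one, supported on the image of $\{k\in\bG(\br):\|k-1\|\le\e\}W$, with $\|f_\e\|\le\e^{-O(1)}$. Write $P_\e=P_{f_\e}$. By \eqref{lip},
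\begin{equation}\label{sand}
N_{(1-O(\e))T}(\bU)\le N_{f_\e}(T)\le N_{(1+O(\e))T}(\bU).
\end{equation}
One fixed $\e$ gives $N_T(\bU)\ll T^a(\log T)^{b-1}$.

Now let $\e$ run over small powers of $2$, and put $\lambda=B\log(1/\e)$ with $B$ a large constant. For $\log T\ge\lambda$ we have $T^{-a}N_{f_\e}(T)=P_\e(\log T)+O(\e)$. So $P_\e$, and hence also its derivative, is $O(\lambda^b)$ on $[\lambda,5\lambda]$. Then \eqref{sand} gives
$$T^{-a}N_T(\bU)=P_\e(\log T)+O(\e\lambda^b)\qquad(2\lambda\le\log T\le4\lambda).$$
Comparing $\e$ with $\e/2$ on $[3\lambda,4\lambda]$, we see that the coefficients of $P_\e-P_{\e/2}$ are $O(\e\lambda^b)$. Thus $P_\e$ converges to a polynomial $P$, and the coefficients of $P_\e-P$ are $O(\e^{1/2})$. Given $T$, choose $\e$ with $2\lambda\le\log T\le4\lambda$. This proves $N_T(\bU)=T^aP(\log T)+O(T^{a-\delta})$ with $\deg P\le b-1$.

\subsection{The leading coefficient}
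By \S\ref{ss:err}, the limit $c=\lim_{s\to a^+}(s-a)^bZ(s,e)$ exists, and the coefficient of degree $b-1$ in $P$ is $c/(a(b-1)!)$. Since the morphisms \eqref{finmor} are finite, a divisor horizontal for $\bM_1$ and $\bM_2$ is horizontal for $\bM_1\wedge\bM_2$. So there is $\bM_*\in\cI$ such that $b_\bM=b$ if and only if $\bM\supset\bM_*$. For $z\in\pi_{\bM_*}(\bU(\q))$ put $c_z=\lim_{s\to a^+}(s-a)^bZ_z(s,e)\ge0$.

\begin{Prop}\label{lead}
We have $c=\sum_zc_z>0$.
\end{Prop}
\begin{proof}
Only the terms $\bM\supset\bM_*$ in \eqref{dec} can have a pole of order $b$. By \eqref{mob} and (U1), their sum is
$$\int_{[\bG]}\sum_x\He(xg)^{-s}\cP_{\bM_*}f(x,g)\,dg=\int_{[\bG]}f(g)\sum_zZ_z(s,g)\,dg.$$
A point above a non-integral point of $\bU_{\bM_*}(\q_\ell)$ meets a component which is not horizontal, hence not critical. By (V2), the function $n(z)^{O(\eta)}\prod_{v\in\Sigma(z)}I_v(z_v,a)$ is therefore integrable on $\bU_{\bM_*}(\A)$ for small $\eta$. By Proposition \ref{fiber} and (U2), we may multiply by $(s-a)^b$ and let $s\to a^+$ under the sum and the integral. Taking $f=f_\e$, using \eqref{lip} and letting $\e\to0$ gives $c=\sum c_z$.

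Let $z_0=\pi_{\bM_*}(u_0)$. Let $\cB^0\subset\cB_{\Sigma_0}$ be the subgroup of $\psi$ for which $\beta_\psi$ has zero residue along every critical component. By the proof of Proposition \ref{fiber}, the other $\psi$ give poles of order less than $b$. Hence
\begin{equation}\label{cz}
c_{z_0}=\frac{|\cB^0|}{|\Pic\bY|}\lim_{s\to a^+}(s-a)^b\int_{\bY(\A)^{\cB^0}}\He(y)^{-s}dy,
\end{equation}
where $\bY(\A)^{\cB^0}$ is the set of points orthogonal to all $\beta_\psi$ with $\psi\in\cB^0$. It contains every $y$ such that $y_v$ is close to $u_0$ for $v\in\Sigma_0$, while for $\ell\notin\Sigma_0$ the point $y_\ell$ is integral or meets a critical $D'_\alpha$ transversally. The integral over these $y$ is comparable to $\prod_{\alpha\text{ critical}}\zeta_{K_\alpha}(e_\alpha(s))$. So $c_{z_0}>0$.
\end{proof}

It remains to identify $c$ for $\cL=-K_\bX$. Here $\bX$ is the original compactification, and the critical components are exactly its boundary components. A function without poles along them is constant, so $\bM_*=\bG$ and $c=c_{z_0}$.

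By purity, $\cB^0$ consists of the $\psi$ with $\beta_\psi\in\Br\bX$. Such a class vanishes on $\bX(\q_\ell)$ for large $\ell$. Then $\psi$ vanishes over $\q_\ell$, by Lemma \ref{orb}(1) and local duality. So its image in $\coker(\hat F_\bG\to\hat F_\bL)$ is zero, and $\psi$ lies in
$$H^1(\q,\ker(\hat F_\bG\to\hat F_\bL))=H^1(\q,\Pic\bU_{\bar\q}).$$
On this group $\psi\mapsto\beta_\psi$ is the cup product with a universal torsor, which is an isomorphism onto $\Br_1\bU/\Br\q$ \cite[Thm.~4.1.1]{Sk}. For $\Sigma_0$ large we conclude that $\cB^0\simeq\Br_1\bX/\Br\q\simeq H^1(\q,\Pic\bX_{\bar\q})$.

The set $\bX(\A)^{\cB^0}$ is the closure of $\bX(\q)$ \cite{Bo1}. Furthermore $\He_v^{-1}dy_v$ is Peyre's local measure, and $\prod_\alpha\zeta_{K_\alpha}$ is the Artin $L$-function of $\Pic\bX_{\bar\q}$. With $\tau_\bX$ denoting Peyre's measure, \eqref{cz} becomes
$$c=\frac1{|\Pic\bU|\prod_\alpha n_\alpha}\cdot|H^1(\q,\Pic\bX_{\bar\q})|\cdot\tau_\bX\big(\overline{\bX(\q)}\big).$$
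The $D_\alpha$ span the effective cone and generate a subgroup of index $|\Pic\bU|$ in $\Pic\bX$. So the first factor is $(b-1)!\,\alpha(\bX)$, and $c/(b-1)!$ is Peyre's constant. This completes the proof of Theorem \ref{main}, given Theorem \ref{scale}.

\section{Almost invariant measures for unipotent flows}\label{s:inv}
\subsection{Notation and statements}
Every proper subgroup in $\cI$ satisfies (ii), so it suffices to prove Theorem \ref{scale} for $\bM'=\bL$. Let $x,g,\bM$ and $p\le R$ be as there, with $h_\bM(xg)\le R$. We take $R$ large, so that constants are absorbed into $R^{O(1)}$. Multiplying $g$ by an element of $\bG(\z_p)$, we assume $xg_p=u_0$. Then $g_p^{-1}\bN_xg_p=\bN$ for all $\bN\in\cI$. The measure $\mu(f)=\cP_\bL f(x,g)$ on $\cX=[\bG]$ is $\tilde\bL(\q_p)$-invariant. Fix an embedding $E\subset\q_p$.

Fix once and for all finitely many principal homomorphisms $\theta_j:\mathrm{SL}_2\to\bL$ over $E$. Let $u_j(t)$ and $a_j(t)$ be the images of the standard unipotent and diagonal one-parameter subgroups. We choose the $\theta_j$ so that the tangent vectors $\dot u_j$ span $\fl$, and so do the $\dot a_j$. For $\bS\in\bar\cI$ and $r\le1$ put
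\begin{gather*}
\bS[r]=\{s\in\bS(\z_p):\|s-1\|\le r\},\qquad W[r]=\{w\in W:\|w_p-1\|\le r\},\\
\Omega(r)=\{k\in\bG(\br):\|k-1\|\le r\}\times W[r].
\end{gather*}
For $\zeta\in\bG(\A)$ let $\Delta_\zeta$ be the lattice of $w\in V$ with $w\zeta_\ell$ integral for all $\ell$, normed by $\|w\zeta_\infty\|$. It has covolume one. Let $\cX(Q)$ be the $W$-invariant set of points $\bG(\q)\zeta$ for which the first minimum of $\Delta_\zeta$ is at least $1/Q$. For such a point, $\Delta_\zeta$ has a basis of vectors of length $\ll Q^{N-1}$, which we call \emph{reduced}.

\begin{Lem}\label{cells}
Let $Q\ge R$. For $\xi\in\cX(Q)$, the map $\omega\mapsto\xi\omega$ is injective on $\Omega(Q^{-N-1})$. For $r\le1/Q$, the set $\cX(Q)$ has a partition into $r^{-O(1)}$ Borel sets, called $r$-cells, which are $W[r]$-invariant and in each of which any two points differ by an element of $\Omega(r)$.
\end{Lem}
\begin{proof}
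A failure of injectivity gives a non-trivial automorphism of $\Delta_\zeta$ which moves each vector of a reduced basis by less than $1/Q$. This is impossible. Now put $\Omega=\Omega(r^{N+1})$ and take a maximal disjoint family of sets $\xi_i\Omega$ with $\xi_i\in\cX(Q)$. Each has volume at least $r^{O(1)}$, and the sets $\xi_i\Omega\Omega^{-1}W[r]$ cover $\cX(Q)$. Make them disjoint.
\end{proof}

Next we recall the uniform spectral gap; see \cite[\S4]{EMMV} and \cite[\S3]{GMO}. There is $\kappa\in(0,1/2)$ with the following property. Let $\bN\in\cI$, and let $\mathrm{SL}_2(\q_p)$ act on $[\tilde\bN_x]$ through the lift of $g_p\theta_jg_p^{-1}$. If $f_1,f_2\in L^2([\tilde\bN_x])$ have mean zero and are fixed by the preimage of $g_p\bN[r]g_p^{-1}$, then
\begin{equation}\label{gap}
|\langle hf_1,f_2\rangle|\le(p/r)^{O(1)}\|h\|^{-\kappa}\|f_1\|_2\|f_2\|_2\qquad(h\in\mathrm{SL}_2(\q_p)).
\end{equation}
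The uniformity in $x$ and $p$ is seen as follows. By strong approximation, no non-zero function of mean zero is $\tilde\bN_x(\q_p)$-invariant. All simple factors at $p$ are split, and $\theta_j$ projects non-trivially to each by Lemma \ref{fin}. Factors of rank at least two obey the bounds of \cite{Oh}. Factors $\mathrm{SL}_2$ obey the Gelbart--Jacquet bound \cite{GJ}, transferred by the Jacquet--Langlands correspondence.

The following theorem is proved in Section \ref{s:nd}.

\begin{Thm}\label{nc}
There is $A\ge1$ such that the following hold for all $Q\ge R$.
\begin{enumerate}
\item $\mu(\cX(Q^A))\ge1-1/Q$.
\item Suppose $h_{\bM''}(xg)\ge Q^A$ for all $\bM''\subsetneq\bM$ in $\cI$, and let $\bS\in\bar\cI$ not contain $\bM$. Then every Borel set $\cG$ with $\mu(\cG)\ge1/2$ contains points $\xi$ and $\xi\omega$ with
$$\omega\in\Omega(1/Q)\quad\text{and}\quad\|w_\bS\omega_p-w_\bS\|\ge Q^{-A}.$$
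\end{enumerate}
\end{Thm}

\subsection{The invariance group}
Suppose that Theorem \ref{scale} fails. Then for each integer $i$ there is a counterexample $(x,g,p,R)$ with $A_0=i$, and we may take $\bM$ independent of $i$. We suppress the index $i$. Fix a non-principal ultrafilter; ``most $i$'' refers to it.

Consider sequences $t=(t_i)$ with $t_i\in\q_{p_i}$. Call $t$ \emph{moderate} if for some $n$ we have $|t|\le R^n$ for most $i$. Call it \emph{negligible} if for each $n$ we have $|t|\le R^{-n}$ for most $i$. Moderate sequences modulo negligible ones form a field $\Bbbk\supset E$, with the non-trivial absolute value $\exp(\lim\log|t|/\log R)$. It is complete: a series whose $n$-th term has absolute value less than $e^{-n}$ can be represented by terms of size at most $R^{-n}$, and then summed for each $i$.

Let $\cF(Q)$ be the set of $W[1/Q]$-invariant $f$ with $\|f\|\le1$. For $k\in\bG(\q_p)$ write $f^k(\xi)=f(\xi k)$, and note that $f\in\cF(Q)$ implies $f^k\in\cF(Q\|k\|\|k^{-1}\|)$. Put
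$$d(k,Q)=\sup_{f\in\cF(Q)}|\mu(f^k)-\mu(f)|.$$
Let $\Lambda\subset\bG(\Bbbk)$ consist of the classes of moderate sequences $k\in\bG(\q_p)$ such that, for each $n$, we have $d(k,R^n)\le R^{-n}$ for most $i$. This condition depends only on the class. The set $\Lambda$ is a group, and it contains all $u_j(\Bbbk)$.

Let $\fs$ be the $\Bbbk$-span of the vectors $\Ad(k)\dot u_j$ with $k\in\Lambda$. It is stable under $\Lambda$, which contains the one-parameter groups generated by these vectors. So $\fs$ is a subalgebra containing $\fl$, and $\fs=\Lie(\bS)\otimes\Bbbk$ with $\bS\in\bar\cI$. As $\Lambda$ preserves $\fs$ and the Killing form,
\begin{equation}\label{norm}
w_\bS k=\pm w_\bS\qquad(k\in\Lambda).
\end{equation}
Choose a basis of $\fs$ among the $\Ad(k)\dot u_j$, and multiply the corresponding one-parameter groups. By the inverse function theorem over $\Bbbk$, the group $\Lambda$ contains a neighborhood of $1$ in $\bS(\Bbbk)$. So for some fixed $n_0\ge2$, every sequence $s\in\bS[R^{-n_0}]$ defines an element of $\Lambda$. Choosing $s$ worst possible for each $i$, we find that for each fixed $n$ and most $i$,
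\begin{equation}\label{alm}
d(s,R^n)\le R^{-n}\qquad\text{for all }s\in\bS[R^{-n_0}].
\end{equation}
From now on $n=n(i)$ is the largest integer $\le i$ satisfying \eqref{alm}. It tends to infinity along the ultrafilter. The estimates below hold for most $i$.

\subsection{Extra invariance}
\begin{Prop}\label{extra}
We have $\bS\supset\bM$.
\end{Prop}
\begin{proof}
Suppose not. Let $Q_0$ be a power of $p$ between $R^{\sqrt n}$ and $R^{\sqrt n+1}$. Let $Q=Q_0^B$, with $B$ a large constant. Define
$$\cD(\xi)=\sup\Big|\frac1{|I|}\int_If(\xi u_j(t))\,dt-\mu(f)\Big|.$$
The supremum is over $f\in\cF(Q_0)$, over $j$, and over the balls $I\subset\{|t|\le\rho\}$ of radius $\rho/Q_0$, where $\rho$ is a power of $p$ in $[Q^{1/(2N)},Q^A]$.

Partition $\cX$ into the $Q_0^{-A}$-cells of $\cX(Q_0^A)$ and the complement of $\cX(Q_0^A)$, which has measure at most $1/Q_0$. Every $f\in\cF(Q_0)$ varies by at most $1/Q_0$ on a cell. So $\cD$ is $\ll1/Q_0$ plus the sum, over $j$, $I$ and the parts of the partition, of the same expression with $f$ replaced by the indicator function of the part. By \eqref{gap}, each of these has $L^2(\mu)$-norm at most $Q_0^{O(1)}\rho^{-\kappa/2}$. There are $Q_0^{O(1)}$ of them for each $\rho$. Hence $\mu(\cD)\ll1/Q_0$ if $B$ is large.

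The function $\cD/2$ belongs to $\cF(Q^{O(1)})\subset\cF(R^n)$. Let $\cG$ be the set of $\xi$ for which the average of $\cD(\xi s)$ over $s\in\bS[R^{-n_0}]$ is at most $Q_0^{-1/2}$. By \eqref{alm} and Markov's inequality, $\mu(\cG)\ge1/2$. Since $Q^A\le R^i$, Theorem \ref{nc}(2) provides $\xi,\xi\omega\in\cG$.

Let $\fr$ be the Killing complement of $\Lie(\bS)$ in $\fg\otimes\q_p$. By good reduction,
\begin{equation}\label{tr}
\|w_\bS\exp Y-w_\bS\|=\|Y\|\qquad(Y\in\fr,\ \|Y\|\le1/p).
\end{equation}
Write $\omega_p=\exp(Y')s_0$ with $Y'\in\fr$ and $s_0\in\bS[1/Q]$. Then $Q^{-A}\le\|Y'\|\le1/Q$. By the definition of $\cG$, there is $s\in\bS[R^{-n_0}]$ such that $\xi'=\xi s$ and $\xi''=\xi\omega s_0^{-1}s$ satisfy $\cD(\xi')+\cD(\xi'')\le2Q_0^{-1/2}$. We have $\xi''=\xi'\exp(Y)\omega'$, where $\omega'$ is the part of $\omega$ away from $p$, and $Y=s^{-1}Y's\in\fr$ has the same norm as $Y'$.

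Write $q(t)=u_j(-t)Yu_j(t)=\sum_{\nu<N}t^\nu Y_\nu$. Then $Y_\nu\in\fr$ and $\|Y_\nu\|\le\|Y\|$. Since $\fl$ has trivial centralizer, also modulo $p$, we can choose $j$ with $\|Y_1\|=\|Y\|$. Let $\rho$ be the largest power of $p$ with $\max_\nu\rho^\nu\|Y_\nu\|\le1/p$. Then $Q^{1/(2N)}\le\rho\le Q^A$, and this maximum is at least $p^{-N}$. As $p>N$, it equals $\|q(t_0)\|$ for some $t_0$ with $|t_0|\le\rho$. Put $k=\exp q(t_0)\in\bG(\z_p)$.

For $|t-t_0|\le\rho/Q_0$ we have $\|q(t)-q(t_0)\|\le1/Q_0$. So for $f\in\cF(Q_0)$,
$$f(\xi''u_j(t))=f(\xi'u_j(t)\exp(q(t))\omega')=f^k(\xi'u_j(t))+O(1/Q).$$
Since $f^k\in\cF(Q_0)$, averaging over $t$ gives $d(k,Q_0)\ll Q_0^{-1/2}$. Thus $k$ defines an element of $\Lambda$. But \eqref{tr} gives $R^{-N}\le\|w_\bS k-w_\bS\|<1$, and hence also $\|w_\bS k+w_\bS\|=1$. This contradicts \eqref{norm}.
\end{proof}

\subsection{Proof of Theorem \ref{scale}}
The measure $\mu$ is the image under $m\mapsto mg$ of a probability measure on $[\tilde\bM_x]$. Let $\mu_0$ be the restriction of that measure to the preimage of $\cX(R^{2A})$. Its mass is at least $1-R^{-2}$. Put $r=R^{-n_1}$ with $n_1=n_0+2A(N+1)$, and let $\cO\subset\tilde\bM_x(\A)$ be the preimage of $g\Omega(r)g^{-1}$.

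We claim that $\cO$ has Tamagawa measure at least $r^{O(1)}$. Use the gauge form dual to $w_\bM(z)$, where $z=\pi_\bM(x)$. A prime $\ell\notin\Sigma(zg)\cup\{p\}$ contributes the volume of $\tilde\bM(\z_\ell)$, which is $1+O(\ell^{-2})$. At another place $v$, the factor of $\cO$ contains the exponential of $\{Y\in\fm_x\otimes\q_v:\|g_v^{-1}Yg_v\|\le r_v\}$. Here $r_v=r/R$ for $v=p,\infty$, and $r_v=\ell^{-O(1)}$ for the remaining $v=\ell$. This set has volume at least $r_v^{O(1)}/h_{\bM,v}(zg)$. The claim follows from $n(zg)\ll h_\bM(zg)\le R$.

By Lemma \ref{cells}, the orbit map of $\cO$ through $\mu_0$-almost any point is at most $|F_\bM|$-to-one. Since $\tau(\tilde\bM_x)=1$, the average of the translates of $\mu_0$ by $\cO$ has a density $\beta\le r^{-O(1)}$. It is invariant under the factor of $\cO$ at $p$.

Let $f\in\cF(1)$. Take $k=a_1(t)$ with $r^{-B}\le|t|\le r^{-B-1}$, where $B$ is a large constant. Then $f^k\in\cF(R^n)$. By Proposition \ref{extra} and \eqref{alm}, translation by $g^{-1}\cO g$ changes $\mu(f^k)$ by $O(R^{-2})$. Using \eqref{gap} in the last step, we get
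$$\mu(f)=\mu(f^k)=\int_{[\tilde\bM_x]}\beta(m)f(mgk)\,dm+O(R^{-2})=\cP_\bM f(x,g)+O(R^{-2}).$$
Since $R\ge i$, this contradicts the choice of the counterexamples. \qed

\section{Non-divergence and a closing lemma}\label{s:nd}
We prove Theorem \ref{nc}, keeping the notation of \S6.1.

\subsection{Non-divergence}
We use the following case of a theorem of Kleinbock and Tomanov \cite[\S8.3]{KT}. Let $\Delta(t)$ be a family of $\z[1/p]$-lattices in $\br^d\times\q_p^d$, obtained from a fixed one by a polynomial map $\q_p\to\mathrm{SL}_d(\q_p)$. Suppose that the covolume of every non-zero primitive submodule is at least $1$ somewhere on a ball $I$. Then the proportion of $t\in I$ for which $\Delta(t)$ has a vector $w\ne0$ with $\|w\|_\infty\|w\|_p<\e$ is at most $p^{O(1)}\e^{\kappa'}$. Both exponents depend only on $d$ and the degree. The factor $p^{O(1)}$ comes from the doubling constant of $\q_p$.

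\begin{Lem}\label{kt}
Let $V'\subset V$ be an $\bL_x$-invariant rational subspace. Give it the norms $w\mapsto\|wg_v\|_v$ for $v\ne p$, and the norm of any $\z_p$-lattice at $p$. Suppose that every non-zero $\bL_x$-invariant rational subspace $V''\subset V'$ has height at least $\lambda^{\dim V''}$ for these norms. Then, outside a set of $l\in[\tilde\bL_x]$ of measure at most $p^{O(1)}\e^{\kappa'}$, the product of the norms of $wl$ is at least $\e\lambda$ for all non-zero rational $w\in V'$.
\end{Lem}
\begin{proof}
Rescaling the real norm, assume $\lambda=1$. Let $u(t)$ lift $g_pu_1(t)g_p^{-1}$. For a rational subspace $V''$, the height of $V''lu(t)$ is a constant times the norm of a polynomial in $t$. It is unbounded unless $l_pu(t)l_p^{-1}$ preserves $V''$. The conjugates of $u$ generate $\tilde\bL_x$, and there are countably many $V''$. So for almost every $l$ the height is bounded only when $V''$ is $\bL_x$-invariant, and it is then at least $1$.

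Only finitely many $V''l$ have height less than $1$. So for almost every $l$ the quoted theorem applies to all large balls centered at $0$. Integrate its conclusion over $l$, using the invariance of the measure under $u(t)$ and Fatou's lemma.
\end{proof}

Theorem \ref{nc}(1) follows from Lemma \ref{kt} with $V'=V$ and Lemma \ref{hts}(3). Let $A_1\ge1$ be an exponent for which it holds.

\subsection{Almost fixed vectors}
Assume the hypothesis of Theorem \ref{nc}(2). The constant $A$ will be chosen last, and no $O(1)$ below depends on it. Let $V'$ be the $\bM_x$-invariant complement of the fixed space $V^{\bM_x}$.

Suppose that a non-zero rational $w\in V'$ is fixed by $\bL_x$. The kernel of the map $\fm_x\to V$, $Y\mapsto wY$, is $\fm''_x$ for some $\bM''\subsetneq\bM$ in $\cI$. The product of the local operator norms of this map, for the norms translated by $g$, is $\ll\|wg\|$. Hence
$$\hgt_g(w\fm_x)\ll\|wg\|^{\dim w\fm_x}\,\hgt_g(\fm_x)/\hgt_g(\fm''_x).$$
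The image $w\fm_x$ is $\bL_x$-invariant. By Lemma \ref{hts}(3) we conclude that
\begin{equation}\label{long}
\|wg\|\ge Q^{A/(2N)}.
\end{equation}

Let $\Pi$ be the $\bL$-equivariant projection of $V$ with kernel $V^\bL$. Let $r$ be a power of $p$ in $[Q^{-A/2},1]$. Define $\|w\zeta\|_r$ like $\|w\zeta\|$, but with the factor at $p$ replaced by
$$\max(\|w\zeta_p\|,\ r^{-1}\|w\zeta_p\Pi\|).$$
Consider a non-zero $\bL_x$-invariant rational subspace $V''\subset V'$. If $\bL_x$ acts non-trivially on it, the new norm multiplies its height by at least $1/r$, because $\Pi$ is integral at $p$ and preserves $V''g_p$. If $\bL_x$ acts trivially, \eqref{long} and Minkowski's theorem apply. In both cases the new height is $\gg r^{-\dim V''/N}$. By Lemma \ref{kt}, outside a set of $l$ of measure $1/Q$,
\begin{equation}\label{far}
\|wlg\|_r\ge r^{-1/N}Q^{-O(1)}\qquad\text{for all non-zero rational }w\in V'.
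\end{equation}

\subsection{Proof of Theorem \ref{nc}(2)}
Let $r_1$ be a power of $p$ in $[Q^{-A_1-1},Q^{-A_1}]$. Put $r_{k+1}=r_k^B$ for $1\le k\le N+1$, where $B$ is a large integer. Again no $O(1)$ depends on $B$, and $A$ is large in terms of $B$.

By Lemma \ref{cells}, for a suitable constant $A_2$, the $r_k$-cells of $\cX(Q^{A_1})$ in which $\cG$ has measure less than $r_k^{A_2}$ carry together at most $r_k$ of the measure of $\cG$. So we can choose $\zeta=lg$ such that $\xi=\bG(\q)\zeta$ lies in $\cG\cap\cX(Q^{A_1})$, and such that for every $k\le N+2$ the estimate \eqref{far} holds with $r=r_k$ and $\mu(\cG\cap\xi\Omega(r_k))\ge r_k^{A_2}$.

Suppose that the conclusion fails. Then the sets
$$\Omega_k=\{\omega\in\Omega(r_k):\|w_\bS\omega_p-w_\bS\|<Q^{-A}\}$$
satisfy $\mu(\xi\Omega_k)\ge r_k^{A_2}$. They are right invariant under $\bL[r_k]$, because $\bL$ fixes $w_\bS$. By \eqref{gap} for $\bL$, there is $t_k$ with $r_k^{-1}\le|t_k|\le r_k^{-O(1)}$ such that $\xi\Omega_ka_j(t_k)$ meets $\xi\Omega_k$ for every $j$. Thus we obtain $\gamma_{kj}\in\bG(\q)$ with
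\begin{equation}\label{ret}
\zeta^{-1}\gamma_{kj}\zeta=\omega\,a_j(t_k)\,\omega'^{-1}\qquad\text{for some }\omega,\omega'\in\Omega_k.
\end{equation}
Let $V_k\subset V$ be the common fixed space of the $\gamma_{k'j}$ with $k'\le k$. These spaces decrease, so $V_k=V_{k+1}$ for some $k\le N+1$. Fix this $k$.

In a reduced basis of $\Delta_\zeta$, the $\gamma_{k'j}$ with $k'\le k$ have entries in $\z[1/p]$ of real and $p$-adic size at most $r_k^{-O(1)}$. The $p$-adic maximum norm in this basis is $w\mapsto\|w\zeta_p\|$. By \eqref{ret}, these elements move $w_\bS\zeta_p^{-1}$ by at most $Q^{-A}r_k^{-O(1)}$. Cramer's rule gives two conclusions. First, $V_k$ is spanned by vectors of $\Delta_\zeta$ of length at most $r_k^{-O(1)}$. Second, the distance from $w_\bS$ to $(V_k\otimes\q_p)\zeta_p$ is at most $Q^{-A}r_k^{-O(1)}<1$.

Since $\bM\not\subset\bS$, the vector $w_\bS$ is not fixed by $\bM$. By good reduction its distance from $V^\bM\otimes\q_p$ is $1$. Hence $V_k\not\subset V^{\bM_x}$, and there is $w\in V_k\cap\Delta_\zeta$ outside $V^{\bM_x}$ of length at most $r_k^{-O(1)}$.

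As $V_k=V_{k+1}$, the integral vector $w^*=w\zeta_p$ satisfies, for each $j$,
$$w^*\omega_p\,a_j(t_{k+1})=w^*\omega'_p\qquad\text{with }\omega_p,\omega'_p\in\bG[r_{k+1}].$$
Since $|t_{k+1}|\ge1/r_{k+1}$, the components of $w^*\omega_p$ of positive weight for $a_j$ have norm at most $r_{k+1}$. So do the components of $w^*\omega'_p$ of negative weight. Thus all components of $w^*$ of non-zero weight have norm at most $r_{k+1}$. The $\dot a_j$ span $\fl$, so good reduction gives $\|w^*\Pi\|\le r_{k+1}$.

Let $w'\ne0$ be the projection of $w$ to $V'$. Then $w'\zeta_p\Pi=w^*\Pi$. The projection onto $V'$ is the value at $\pi_\bM(x)$ of an equivariant morphism $\bU_\bM\to\operatorname{End}(V)$. So Lemma \ref{hts}(1) and $h_\bM(xg)\le R$ give
$$\|w'\zeta\|_{r_{k+1}}\le R^{O(1)}r_k^{-O(1)}\le r_k^{-O(1)}.$$
By \eqref{far}, the left side is at least $r_k^{-B/N}Q^{-O(1)}$. This is a contradiction when $B$ is large. \qed

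\end{document}
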